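# Tight Speed–Accuracy Tradeoffs for the Fourier Transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** In exact arithmetic with unit-cost constants, the Fast Fourier Transform (FFT) is now known not to be optimal. Numerical algorithms, however, are approximate and use constants of finite length. We determine the cost of approximating the Fourier transform when each gate pays for the bits of its constants. Conditioning, memory, depth and scaling are unrestricted.

Approximating the $n$-point discrete Fourier transform to within $2^{-p}$ costs $\Theta(np)$ throughout the range $(\log n)^{1/2+\delta}\le p\le n$. At accuracy $1/\mathrm{poly}(n)$, it follows that $\Theta(n\log n)$ additions, subtractions, halvings and multiplications by $i$ are necessary and sufficient. The textbook FFT uses order $n\log^2 n$ such operations. For the Walsh–Hadamard transform the cost is $n(\log n)^{1/2+o(1)}$ whenever $p\ge\sqrt{\log n}$. All bounds are unconditional. The lower bounds come from submatrices with many small singular values, and the upper bound for the discrete Fourier transform from an in-place unitary factorization with a bounded number of layers.

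## 1 Introduction

The normalized discrete Fourier transform (DFT) of order $q$ is the unitary matrix
$$F_q(x,y)=q^{-1/2}e^{-2\pi i xy/q},\qquad 0\le x,y<q .$$
For $n$ a power of two, the Walsh–Hadamard transform is $H_n=F_2^{\otimes\log n}$. The FFT [9] applies either transform in $O(n\log n)$ operations.

Morgenstern [15] proved an $\Omega(n\log n)$ lower bound for $\sqrt n\,F_n$ when the constants are bounded. His proof uses a large determinant, which the normalized transform does not have. Ailon treated the normalized transform, first for orthogonal gates [1] and then for well conditioned computations [2]. In [3] he showed that a $b$-fold speedup causes overflow or underflow in $\Omega(n)$ orthogonal directions. These bounds stop being superlinear when the condition number reaches $\log n$. The main open problem of [3] is to rule out an algorithm with $O(n)$ gates and words of $O(\log\log n)$ bits.

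In 2026, preprints of OpenAI [18,19] gave exact algorithms with $o(n\log n)$ operations. Later work, described and extended by Tomar [22], reaches $n(\log n)^{1/2+o(1)}$ gates. It also gives a lower bound of $\Omega(n\sqrt{\log n})$, which relies on a preprint theorem about the asymptotic spectrum of tensors that [22] takes as a hypothesis. That lower bound tolerates errors of low rank and sparse errors. As stated, it does not cover errors that are merely small.

This leaves open the numerical question behind [3]: what does a given accuracy cost when ill conditioning is allowed?

### 1.1 Our Contribution

The *length* of a linear circuit is, up to a constant factor, its number of gates plus the number of bits in its constants. Let $\Lambda(F,p)$ be the least length of a circuit that approximates some rescaling of $F$ with root mean square error $2^{-p}$. Section 2 has the exact definitions.

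**Theorem 1.1.** *Let $n\ge2$ be a power of two and let $p\ge1$.*

*(i) There are absolute constants $c,C>0$ such that*
$$\Lambda(F_n,p)\ge n\big(c\min\{p,n\}-C\big),\qquad \Lambda(H_n,p)\ge n\big(c\min\{p,\sqrt{\log n}\}-C\big).$$

*(ii) For every fixed $\delta>0$,*
$$\Lambda(F_n,p)=O\big(n(p+(\log n)^{1/2+\delta})\big),\qquad \Lambda(H_n,p)=O\big(n(\log n)^{1/2+\delta}\big).$$
*Moreover, $F_n$ can be approximated with $O(n(p+\log n))$ gates of the forms $u+v$, $u-v$, $iu$ and $u/2$. Both circuits for $F_n$ have error at most $2^{-p}$ in spectral norm, without rescaling.*

The theorem has three consequences.

- **The tradeoff for the DFT is tight.** We have $\Lambda(F_n,p)=\Theta(np)$ for $(\log n)^{1/2+\delta}\le p\le n$. In this range the order $n\log n$ can be beaten exactly when $p=o(\log n)$.
- **The two transforms separate.** At accuracy $1/\mathrm{poly}(n)$ the DFT costs $\Theta(n\log n)$, while the Walsh–Hadamard transform costs $n(\log n)^{1/2+o(1)}$.
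- **Short words rule out linear size.** With constants of $O(\log\log n)$ bits, neither transform can be approximated by $O(n)$ gates to accuracy $(\log n)^{-\omega(1)}$. This answers the question of [3] at such accuracies, when the word size limits the constants.

We do not settle that question in full. The lower bounds give nothing superlinear at constant accuracy. They also give no superlinear bound on the number of gates if $p$-bit constants have unit cost.

The lower bound combines Morgenstern's induction on minors with Liouville's principle that a nonzero integer has modulus at least one. Ill conditioning of Fourier submatrices is well studied [5,21]. Here we need a constant fraction of the singular values to lie in a prescribed window.

The upper bound follows the plan of Harvey and van der Hoeven [13]: pass to a multidimensional transform, and then use the synthetic roots of unity of Nussbaumer and Quandalle [17]. We replace their resampling step by Lemma 6.2. That lemma uses oblivious amplitude amplification [7] and borrowed workspace in the style of [6]. Mosca and Zalka [16] used amplitude amplification for exact quantum Fourier transforms, and in-place tensor factors are central to [18].

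The exponent $1/2+\delta$ for exact computation of $H_n$ is not new. We include a proof because we need to control its constants.

## 2 Computational Model and Notation

A *circuit* has complex inputs $x_1,\dots,x_n$. Each gate computes
$$(au+bv)/q$$
from two earlier values $u,v$. Here $a,b\in\mathbb Z[i]$ are not both zero, and $q$ is a positive integer. The *length* of the gate is $\log(q+|a|+|b|)$, which is at least $1$. The length of the circuit is the sum of the lengths of its gates. Any values may be designated as outputs, in any order, so permutations are free.

We call $u+v$, $u-v$, $iu$ and $u/2$ the *shift-and-add* gates. For these, or for any fixed finite set of gates, length and number of gates agree up to a constant factor.

Logarithms are base $2$. We write $\|A\|$ and $\|A\|_F$ for the spectral and Frobenius norms, and $\sigma_1(A)\ge\sigma_2(A)\ge\cdots$ for the singular values. A matrix is *monomial* if it has at most one nonzero entry in each row and column.

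### 2.1 Numerical Architecture

As in [3], we measure accuracy on a Gaussian input. A matrix $M$ is an *$\varepsilon$-approximation* of an $n\times n$ unitary $F$ if, for some complex $\gamma\neq0$,
$$\|M/\gamma-F\|_F\le\varepsilon\sqrt n .$$
The left side divided by $\sqrt n$ is the root mean square error per coordinate on a standard Gaussian input. We let $\Lambda(F,p)$ be the least length of a circuit that computes a $2^{-p}$-approximation of $F$.

Arithmetic on the data is exact, so overflow and underflow cost nothing. A rotation or scaling gate of [3] whose rational entries fit in $B$-bit words has length $O(B)$.

The lower bound also covers real circuits for the real embedding of $F_n$. Set the imaginary inputs to zero and combine each output pair as $u+iv$. This adds $O(n)$ to the length and multiplies $\varepsilon$ by at most $\sqrt2$.

## 3 The Spread of the Minors

Our potential function is the ratio between the largest and the smallest nonzero minor.

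**Lemma 3.1.** *If a circuit of length $L$ computes $M$, then $|\Delta'/\Delta|\le2^L$ for any two nonzero minors $\Delta,\Delta'$ of $M$.*

*Proof.* Let $A_t$ have as its rows the coefficient vectors of the inputs and of the first $t$ gates. Let $Q_t$ be the product of the denominators of these gates, and $L_t$ their total length. We claim that, for each minor $\Delta$ of $A_t$, the number $Q_t\Delta$ is a Gaussian integer of modulus at most $2^{L_t}$.

This holds for $A_0=\mathrm{Id}$. Let gate $t$ be $(au+bv)/q$. If a minor avoids the new row, then $Q_t\Delta=q\,Q_{t-1}\Delta$. Otherwise, linearity in that row gives
$$Q_t\Delta=\pm a\,Q_{t-1}\Delta_1\pm b\,Q_{t-1}\Delta_2,$$
where each $\Delta_j$ is zero or a minor of $A_{t-1}$. The claim follows by induction.

Up to sign, every nonzero minor of $M$ is a minor of the last $A_t$. After multiplication by the last $Q_t$, its modulus therefore lies in $[1,2^L]$. ∎

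A single minor can change greatly under a small perturbation. The next lemma obtains a small nonzero minor from a condition that is stable.

**Lemma 3.2.** *Let $F$ be an $n\times n$ unitary matrix. Suppose that a submatrix $A$ with at most $n/2$ rows has at least $\alpha n$ singular values in $[\theta_1,\theta_2]$, where $\alpha,\theta_1>0$. If $\varepsilon\le\theta_1\sqrt\alpha/4$, then every circuit computing an $\varepsilon$-approximation of $F$ has length at least*
$$\frac{\alpha n}{2}\log\frac1{\theta_2}-6n .$$

*Proof.* We may assume $\theta_2\le1/2$, since otherwise the bound is negative. We will compare two minors of the same order, so we may divide $M$ by $\gamma$. Then $\|M-F\|_F\le\varepsilon\sqrt n$ and $\varepsilon\le1/8$.

Let $A'$ be the submatrix of $M$ in the position of $A$. Mirsky's inequality [14] gives
$$\sum_j\big(\sigma_j(A')-\sigma_j(A)\big)^2\le\|A'-A\|_F^2\le\varepsilon^2n .$$
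Thus at most $4\varepsilon^2n/\theta_1^2\le\alpha n/4$ singular values move by more than $\theta_1/2$. Hence at least $\alpha n/2$ indices $j$ satisfy $0<\sigma_j(A')\le2\theta_2$. Let $k\le n/2$ be the largest of them.

Since $\sigma_k(A')>0$, the matrix $A'$ has a nonzero minor $\Delta$ of order $k$. We have $\sigma\le e^{\sigma^2/2}$ for all $\sigma\ge0$, and $\|A'\|_F^2\le4n$. Therefore
$$|\Delta|\le\prod_{j\le k}\sigma_j(A')\le e^{2n}(2\theta_2)^{\alpha n/2}.$$

Now apply Mirsky's inequality to $M$ and $F$. At most $n/16$ singular values of $M$ are below $1/2$, so $\sigma_k(M)\ge1/2$. By the Cauchy–Binet formula, the squared moduli of the order-$k$ minors of $M$ sum to at least $4^{-k}$. There are at most $4^n$ such minors, so one of them satisfies $|\Delta'|\ge2^{-2n}$. Lemma 3.1 applied to $\Delta$ and $\Delta'$ gives the bound. ∎

## 4 Lower Bounds from Ill Conditioned Submatrices

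We prove Theorem 1.1(i) using Lemma 6.1. That lemma supplies, at each *admissible* scale $s$, a submatrix with
$$\alpha=2^{-10},\qquad\theta_1=2^{-64s},\qquad\theta_2=2^{-s/32}.$$
Put $s^*=\min\{(p-7)/64,\ n/16\}$ for $F_n$, and $s^*=\min\{(p-7)/64,\ \sqrt{\log n}\}$ for $H_n$.

If $s^*\ge2$, there is an admissible $s\in[s^*/2,s^*]$. For this $s$ we have $2^{-p}\le2^{-64s-7}=\theta_1\sqrt\alpha/4$. Lemma 3.2 now gives
$$\Lambda\ge n\big(2^{-17}s^*-6\big).$$
For $s^*<2$ this inequality is trivial. Part (i) follows with $c=2^{-23}$ and $C=7$. ∎

Compare this with the argument of [3], which finds ill conditioned steps inside a fast algorithm. Here the ill conditioned matrices belong to the target. Every accurate algorithm must reproduce them, and short rational constants cannot do so.

## 5 A Matching Algorithm

A diagonal matrix of $p$-bit constants can be applied at cost $O(np)$. The FFT has $\log n$ such layers, and we can afford only $O(1)$. All other work will be done exactly, with short constants.

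Put $\widetilde H_n=(e^{i\pi/4}F_2)^{\otimes\log n}$. This is a unit-modulus multiple of $H_n$ with entries in $\mathbb Q(i)$. The usual butterfly algorithm computes it with $O(n\log n)$ shift-and-add gates.

**Proposition 5.1.** *For every fixed $\delta>0$, the matrix $\widetilde H_n$ has an exact circuit of length $O(n(\log n)^{1/2+\delta})$.*

The proof is in Appendix D. It gives the bound for $H_n$ in Theorem 1.1(ii).

**Lemma 5.2.** *For every sufficiently large power of two $n$ there is a power of two $r=O(\log n)$ with the following property. The matrix $F_n$ is a product of $O(1)$ matrices, each with dimensions $O(n)$ and spectral norm $O(1)$, and each of one of these types:*

*(a) a monomial matrix, possibly rectangular;*

*(b) a matrix $\mathrm{Id}\otimes F_r$;*

*(c) a matrix that has both an exact circuit of length $O(n(\log n)^{1/2+\delta})$ and an exact shift-and-add circuit with $O(n\log n)$ gates.*

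*Proof.* Apply one Cooley–Tukey step, with two factors of order $\Theta(\sqrt n)$. It then suffices to treat $\mathrm{Id}_b\otimes F_{n_1}$, where $bn_1=n$ and $b=\Theta(\sqrt n)$ is a power of two.

Multiply the odd primes in increasing order for as long as the product is at most $n_1$. Then multiply by a power of two to reach a number $P\in[2n_1,4n_1)$. By Chebyshev's bounds,
$$P=q_1\cdots q_k,\qquad q_j=O(\log n),\qquad k=O(\log n/\log\log n),$$
where the $q_j$ are pairwise coprime.

Lemma A.2 expresses $F_{n_1}$ through two copies of $F_P$ and monomial matrices of bounded norm. By the Chinese remainder theorem, $F_P$ equals $\bigotimes_jF_{q_j}$ up to permutations of rows and columns [11].

Let $r$ be the least power of two with $r\ge2\max_jq_j$. The power of two $16^kr$ is $n^{o(1)}$, so it divides $b$ when $n$ is large. It remains to treat
$$\mathrm{Id}_r\otimes\bigotimes_{j}\big(\mathrm{Id}_{16}\otimes F_{q_j}\big).$$

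Factor each $\mathrm{Id}_{16}\otimes F_{q_j}$ by Lemma 6.2, and take tensor products layer by layer. The number of layers is still an absolute constant. The monomial layers remain unitary and monomial. Up to permutations, each other layer is a direct sum of matrices $\mathrm{Id}_r\otimes\Phi$, where
$$\Phi=F_{M_1}\otimes\cdots\otimes F_{M_k},\qquad M_j\mid2r,\qquad\sum_j\log M_j=O(\log n).$$

Apply Lemma A.3 to every summand. Its factors $E$, $E^{-1}$ and $\Pi_0$ contribute layers of types (a) and (b). In its factor $S$, replace each Hadamard matrix by $\widetilde H$. This changes $S$ by a scalar of modulus one, which we correct in an adjacent monomial layer.

There are $O(\log\log n)$ Hadamard stages in $S$, each of order at most $2^k$. Proposition 5.1, applied with $\delta/2$, gives cost $O((\log n)^{1/2+\delta})$ per entry for $S$. The butterfly algorithm instead gives $O(\log r+\sum_j\log M_j)=O(\log n)$ gates per entry. So the direct sum of the matrices $S$ has type (c). ∎

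*Proof of Theorem 1.1(ii) for $F_n$.* Let $\tau(n,p)$ be the least length, divided by $n$, of a circuit within spectral distance $2^{-p}$ of $F_n$. We may assume $p\ge\max\{4,\sqrt{\log n}\}$.

It suffices to approximate each factor in Lemma 5.2 to within $2^{-p-O(1)}$. A monomial factor costs $O(p)$ per entry, by Lemma A.1 with $r=1$ followed by $O(1)$ doublings. Hence
$$\tau(n,p)=O\Big(\tau\big(r,p+O(1)\big)+p+(\log n)^{1/2+\delta}\Big).$$

After two applications the remaining order is $r'=O(\log\log n)=O(\log p)$. Lemma A.1, with accuracy parameter $p+\log r'+O(1)$, gives $\tau(r',p+O(1))=O(p)$. The same lemma handles any order too small for Lemma 5.2.

Using the second circuit in (c) throughout gives the shift-and-add bound. ∎

## 6 Main Technical Lemmas

Call $s$ *admissible for $F_n$* if it is a power of two with $2\le s\le n/16$. Call $s$ *admissible for $H_n$* if $s^2$ is an odd integer at most $\log n$.

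**Lemma 6.1.** *Let $F$ be $F_n$ or $H_n$, and let $s$ be admissible for $F$. Then $F$ has a submatrix with at most $n/2$ rows and at least $n/1024$ singular values in $[2^{-64s},\,2^{-s/32}]$.*

The proof is in Appendix B. Both transforms contain many copies of $d\times d$ blocks whose determinant has modulus $2^{-\Theta(d^2)}$. In the DFT we can choose $d$ freely. In the Walsh–Hadamard transform, typical blocks have $d$ of order at most $\sqrt{\log n}$. This accounts for the difference between the two lower bounds.

**Lemma 6.2.** *There is an absolute constant $K$ such that, for every $q\ge1$,*
$$\mathrm{Id}_{16}\otimes F_q=D_K\Phi_KD_{K-1}\cdots\Phi_1D_0 .$$
*Each $D_t$ is a unitary monomial matrix, and each $\Phi_t$ is a direct sum of matrices $F_M$ with $M<4q$ a power of two.*

The proof is in Appendix C. The lemma adds no coordinates, and all its factors are unitary. Both facts matter because we take a tensor product of $k$ such factorizations. A constant loss in dimension or conditioning in each would become a loss of $2^{\Omega(k)}$.

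## 7 Future Work

The main gap is at low accuracy. For $p\ll\sqrt{\log n}$ our lower bound is $\Omega(np)$, while our upper bound stays at $n(\log n)^{1/2+o(1)}$. Does constant accuracy already require length $n(\log n)^{\Omega(1)}$?

A second problem is to bound the number of gates in an approximate circuit whose constants are arbitrary. Lemma 3.1 cannot do this, because $n$ gates with long constants already produce very small minors.

Finally, Lemma 6.1 uses the divisors of $n$. It would be interesting to extend the lower bound to transforms of prime order.

## References

1. N. Ailon. A lower bound for Fourier transform computation in a linear model over 2×2 unitary gates using matrix entropy. *Chicago J. Theoret. Comput. Sci.*, 2013.
2. N. Ailon. An $n\log n$ lower bound for Fourier transform computation in the well conditioned model. arXiv:1403.1307.
3. N. Ailon. Tighter Fourier transform complexity tradeoffs. arXiv:1404.1741.
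4. J. Alman and R. Williams. Probabilistic rank and matrix rigidity. *STOC*, 2017.
5. A. Barnett. How exponentially ill-conditioned are contiguous submatrices of the Fourier matrix? *SIAM Review*, 2022.
6. M. Ben-Or and R. Cleve. Computing algebraic formulas using a constant number of registers. *SIAM J. Comput.*, 1992.
7. D. Berry, A. Childs, R. Cleve, R. Kothari and R. Somma. Exponential improvement in precision for simulating sparse Hamiltonians. *STOC*, 2014.
8. L. Bluestein. A linear filtering approach to the computation of discrete Fourier transform. *IEEE Trans. Audio Electroacoust.*, 1970.
9. J. Cooley and J. Tukey. An algorithm for the machine calculation of complex Fourier series. *Math. Comp.*, 1965.
10. P. Frankl and R. Wilson. Intersection theorems with geometric consequences. *Combinatorica*, 1981.
11. I. J. Good. The interaction algorithm and practical Fourier analysis. *J. Roy. Statist. Soc. B*, 1958.
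12. S. Graham and G. Kolesnik. *Van der Corput's Method of Exponential Sums*. Cambridge University Press, 1991.
13. D. Harvey and J. van der Hoeven. Integer multiplication in time $O(n\log n)$. *Ann. of Math.*, 2021.
14. L. Mirsky. Symmetric gauge functions and unitarily invariant norms. *Quart. J. Math.*, 1960.
15. J. Morgenstern. Note on a lower bound on the linear complexity of the fast Fourier transform. *J. ACM*, 1973.
16. M. Mosca and C. Zalka. Exact quantum Fourier transforms and discrete logarithm algorithms. *Int. J. Quantum Inf.*, 2004.
17. H. Nussbaumer and P. Quandalle. Computation of convolutions and discrete Fourier transforms by polynomial transforms. *IBM J. Res. Dev.*, 1978.
18. OpenAI. Finite tensor savings and exact Fourier circuits. Preprint, September 2026.
19. OpenAI. An explicit power saving for the exact discrete Fourier transform. Preprint, September 2026.
20. N. Pippenger. On the evaluation of powers and monomials. *SIAM J. Comput.*, 1980.
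21. R. Shah and J. Urschel. On the exponential rate of the condition number of Fourier submatrices and Vandermonde matrices. arXiv:2604.15135.
22. T. S. Tomar. Lower bounds for inner product and Kronecker powers: composite moduli, threshold gates, and linear circuits of every depth. arXiv:2612.00720.

## A Useful Lemmas

The first lemma is the usual table method for addition chains (see [20]).

**Lemma A.1.** *Let $p\ge4$. Every $r\times r$ matrix with entries of modulus at most $1$ can be approximated entrywise to within $2^{-p}$ using $O(rp(1+r/\log p))$ shift-and-add gates.*

*Proof.* Let $w=\lceil\frac12\log p\rceil$ and $J=\lceil(p+1)/w\rceil$. Truncate the real and imaginary parts of each entry to the form $\sum_{j=0}^Jd_j2^{-jw}$, with integers $|d_j|<2^w$.

For each input, tabulate its multiples by $1,\dots,2^w-1$, and $i$ times each of these. This takes $O(\sqrt p)$ gates per input. Compute each output by Horner's rule in $J+1$ rounds. A round uses at most $2r$ additions or subtractions, and $w$ halvings. ∎

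**Lemma A.2** (Bluestein [8], with a norm bound). *There is an absolute constant $C_0$ with the following property. For $M\ge2q$ there are a unitary diagonal $X$ and a diagonal $D$ with $\|D\|\le C_0$ such that $F_q=XTX$, where $T$ is the leading $q\times q$ block of $F_M^{-1}DF_M$.*

*Proof.* Put $X(x,x)=e^{-\pi ix^2/q}$ and $t_j=q^{-1/2}e^{\pi ij^2/q}$. Then $F_q=XTX$ with $T(x,y)=t_{x-y}$. The matrix $T$ is the leading block of the circulant of order $M$ whose entries are $t_j$ for $|j|<q$ and zero otherwise.

The eigenvalues of this circulant have the form $\sum_{|j|<q}t_je^{2\pi ij\theta}$. Van der Corput's test [12, Theorem 2.2] says that, if $f''=\lambda>0$ on an interval $I$, then
$$\sum_{j\in I}e^{2\pi if(j)}=O\big(|I|\lambda^{1/2}+\lambda^{-1/2}\big).$$
Taking $\lambda=1/q$ shows that the eigenvalues are $O(1)$. ∎

**Lemma A.3** (after [17]). *Let $r$ be a power of two and let $\Phi=F_{M_1}\otimes\cdots\otimes F_{M_k}$, where each $M_j$ divides $2r$. Then*
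$$\mathrm{Id}_r\otimes\Phi=\Pi_0\,(E\otimes\mathrm{Id})\,S\,(E^{-1}\otimes\mathrm{Id}).$$
*Here $\Pi_0$ is a permutation matrix and $E$ is $F_r$ times a unitary diagonal. The matrix $S$ is a product of signed permutation matrices and $\log(2r)$ matrices $\mathrm{Id}\otimes H_{2^{k_t}}$, with $k_t\le k$ and $\sum_tk_t=\sum_j\log M_j$.*

*Proof.* Put $\zeta=e^{-\pi i/r}$. The radix-2 FFT writes $F_{M_j}$ in $\log M_j$ stages. Each stage consists of permutations, a diagonal of powers of $\zeta$, and $\mathrm{Id}\otimes F_2$. Pad with identity stages and tensor the factorizations stage by stage. This gives a factorization of $\Phi$ in $\log(2r)$ stages.

The derivation uses only $\zeta^r=-1$. Replacing $\zeta$ by $\zeta^u$ with $u$ odd therefore gives a factorization of the matrix $\Phi_u$ obtained by the same replacement in $\Phi$. Since $u$ is invertible modulo each $M_j$, the matrix $\Phi_u$ is $\Phi$ with its rows permuted.

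Let $Y$ be the signed permutation matrix of multiplication by $y$ on $\mathbb C[y]/(y^r+1)$. Define $S$ by substituting $Y$ for $\zeta$ in the factorization. The matrix $E(a,l)=F_r(a,l)\zeta^l$ satisfies $EYE^{-1}=\operatorname{diag}(\zeta^{2a+1})$. Hence
$$(E\otimes\mathrm{Id})\,S\,(E^{-1}\otimes\mathrm{Id})=\bigoplus_{0\le a<r}\Phi_{2a+1},$$
and a permutation of the rows finishes the proof. ∎

## B Proof of Lemma 6.1

Call a $d\times d$ matrix $V$ *steep* if
$$\|V\|\le1,\qquad\|V^{-1}\|\le2^{8d},\qquad|\det V|\le2^{-d^2/4}.$$
A steep matrix has at least $d/64$ singular values in $[2^{-8d},2^{-d/8}]$. Indeed, $\sum_j\log(1/\sigma_j)\ge d^2/4$. The singular values above $2^{-d/8}$ contribute at most $d^2/8$ to this sum, and each of the others contributes at most $8d$.

**The DFT.** Put $d=s$, $m=16d$ and $\omega=e^{-2\pi i/m}$. Let $V$ be the leading $d\times d$ block of $F_m$, so that $\|V\|\le1$. For $0\le a,b<d$ we have
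$$\frac{|a-b|}{4d}\le|\omega^a-\omega^b|\le\frac\pi8<\frac12 .$$
The Vandermonde formula gives $|\det V|\le2^{-d(d-1)/2}\le2^{-d^2/4}$.

The columns of $(\sqrt m\,V)^{-1}$ are the coefficient vectors of the Lagrange polynomials $\prod_{b\ne a}(y-\omega^b)/(\omega^a-\omega^b)$. Each has $\ell_1$ norm at most
$$\frac{2^{d-1}(4d)^{d-1}}{a!\,(d-1-a)!}\le\frac{(16d)^{d-1}}{(d-1)!}\le(16e)^d .$$
Therefore $\|V^{-1}\|\le\sqrt{md}\,(16e)^d\le2^{8d}$, and $V$ is steep.

Write $n=mR$. Index the rows of $F_n$ by $x=x_1+Rx_2$ and the columns by $y=y_2+my_1$, where $0\le x_1,y_1<R$ and $0\le x_2,y_2<m$. Then
$$F_n(x,y)=F_m(x_2,y_2)\;e^{-2\pi ix_1y_2/n}\;F_R(x_1,y_1).$$
Keep the rows with $x_2<d$ and the columns with $y_2<d$. The resulting submatrix is $V\otimes\mathrm{Id}_R$ times a unitary matrix. It has $n/16$ rows, and at least $Rd/64=n/1024$ of its singular values lie in the required interval.

**The Walsh–Hadamard transform.** Put $\nu=s^2$, which is odd. Let $A$ be the submatrix of $F_2^{\otimes\nu}$ indexed by the strings of weight less than $\nu/2$. Then $A\otimes H_{n/2^\nu}$ is a submatrix of $H_n$ with $n/2$ rows. It suffices to find $2^\nu/1024$ singular values of $A$ in the required interval.

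By the Clebsch–Gordan rule, $(\mathbb C^2)^{\otimes\nu}$ is an orthogonal sum of irreducible representations of $U(2)$. On a component of dimension $2d$, the matrix $g^{\otimes\nu}$ acts as $\det(g)^j\,\mathrm{Sym}^{2d-1}(g)$, where $2j+2d-1=\nu$. The component has an orthonormal basis of vectors of Hamming weights $j,j+1,\dots,j+2d-1$. Exactly the first $d$ have weight less than $\nu/2$. Thus $A$ is unitarily equivalent to a direct sum of matrices $\pm V_d$, where $V_d$ is the leading $d\times d$ block of $\mathrm{Sym}^{2d-1}(F_2)$.

Write
$$F_2=GDG^T,\qquad G=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad D=\operatorname{diag}\big(2^{-1/2},-2^{1/2}\big).$$
The matrix $\mathrm{Sym}^{2d-1}(G)$ is lower unitriangular. Therefore $V_d=G_dD_dG_d^T$, where $G_d$ and $D_d$ are the leading blocks of the corresponding symmetric powers. The diagonal entries of $D_d$ are $\pm2^{t-d+1/2}$ for $0\le t<d$, so
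$$|\det V_d|=2^{-d^2/2}.$$
Also $G_d^{-1}$ is the leading block of $\mathrm{Sym}^{2d-1}(G^{-1})$, and $\|G^{-1}\|\le2$. Hence
$$\|V_d^{-1}\|\le2^{2d}\cdot2^{d}\cdot2^{2d}=2^{5d},$$
and $V_d$ is steep.

It remains to count components. Let $Z=|\nu-2w|$, where $w$ is the weight of a uniformly random string. Then $\mathbb EZ^2=s^2$ and $\mathbb EZ^4\le3s^4$. On a component of dimension $2d$, the value $Z$ is uniformly distributed on $\{1,3,\dots,2d-1\}$.

The Paley–Zygmund inequality gives $\Pr[Z\ge s/2]\ge3/16$. So the components with $d\ge s/4$ make up at least $3/16$ of the dimension. In every component, $Z\ge d$ on at least half of the dimension. So the components with $d>8s$ make up at most $2\Pr[Z>8s]\le1/32$ of it.

The components with $s/4\le d\le8s$ therefore make up at least $1/8$ of the dimension. Each contributes at least $2d/128$ singular values in $[2^{-64s},2^{-s/32}]$, for a total of at least $2^\nu/1024$. ∎

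## C Proof of Lemma 6.2

Call a matrix a *layer* if it is unitary and monomial, or is a direct sum of matrices $F_M$ with $M<4q$ a power of two. Recall that $F_M^{-1}$ is $F_M$ with its rows permuted.

Take the power of two $M\in[2q,4q)$, and apply Lemma A.2. The matrix $T$ is unitary. Fix an absolute integer $t\ge1$ such that $\varphi=\pi/(4t+2)$ satisfies $C_0\sin\varphi\le1$.

Every complex number of modulus at most one is the average of two numbers of modulus one. Hence $D\sin\varphi=(D'+D'')/2$ with $D',D''$ unitary and diagonal. Define
$$U=(F_2\otimes\mathrm{Id}_M)\,\big(F_M^{-1}D'F_M\oplus F_M^{-1}D''F_M\big)\,(F_2\otimes\mathrm{Id}_M).$$
This is a product of $O(1)$ layers, and its leading $q\times q$ block is $T\sin\varphi$.

Let $\Pi$ project onto the first $q$ coordinates, and put
$$\mathcal R=(2U\Pi U^*-\mathrm{Id})(\mathrm{Id}-2\Pi).$$
Since $2U\Pi U^*-\mathrm{Id}=U(2\Pi-\mathrm{Id})U^*$, this too is a product of $O(1)$ layers. For a unit vector $x$ in the range of $\Pi$, write
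$$Ux=\sin\varphi\;Tx+\cos\varphi\;z,\qquad\Pi z=0,\quad\|z\|=1 .$$
We have $U\Pi U^*(Ux)=Ux$ and $U\Pi U^*(Tx)=\sin\varphi\;Ux$. So both factors of $\mathcal R$ preserve the plane spanned by $z$ and $Tx$. In this plane they are the reflections in the lines through $z$ and $Ux$. Their product rotates by $2\varphi$, from $z$ towards $Tx$. Since $(2t+1)\varphi=\pi/2$, we obtain $\mathcal R^tUx=Tx$.

By unitarity, $\mathcal R^tU=T\oplus G$ for some unitary $G$ of order $2M-q<7q$. Multiplying on both sides by $X\oplus\mathrm{Id}$, we see that $F_q\oplus G$ is a product of $O(1)$ layers.

Now consider sixteen blocks of $q$ coordinates. Choose two blocks $x,y$, and choose $2M-q$ coordinates $w$ from the other blocks. Apply $F_q\oplus G$ to $(x,w)$, and then its inverse to $(y,w)$. The result is $(F_qx,F_q^{-1}y,w)$. A permutation of the second block turns $F_q^{-1}y$ into $F_qy$.

Repeat this for eight disjoint pairs of blocks. Finally, insert identity layers so that the two kinds of layer alternate and their number does not depend on $q$. ∎

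## D Proof of Proposition 5.1

The plan is to find a fixed network whose wires carry arrays, and then recurse. This framework is due to OpenAI [18,19]. We use the set systems of Frankl and Wilson [10], and interpolation of parity on the middle Hamming weights as in Alman and Williams [4].

**Arrays.** An *array* is a complex function on $\mathbb F_2^{m\times k}\times\mathbb F_2^{m\times k}$. For $A\in\mathbb F_2^{m\times m}$, let $T(A)$ multiply the character indexed by $(\xi,\eta)$ by
$$(-1)^{\langle A,B\rangle},\qquad B=\xi\eta^T,\qquad\langle A,B\rangle=\sum_{i,j}A_{ij}B_{ij}.$$
Thus $T(A+A')=T(A)T(A')$.

Suppose $A$ has rank $r$. After a linear change of addresses, $T(A)$ is convolution with $2^{-rk}(-1)^{x\cdot y}$ along $\mathbb F_2^{rk}\times\mathbb F_2^{rk}$. Expanding $(x+x')\cdot(y+y')$ shows that $T(A)$ equals $\mathrm{Id}\otimes H_{4^{rk}}$ up to signed permutations of rows and columns.

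A *scheme* is a fixed circuit with rational constants that acts entrywise on arrays and may also use gates $T(A)$. Its *cost* is the sum of the ranks of the matrices $A$ in these gates.

**Claim.** *For every $\delta>0$ there are $m\ge2$, a power of two $W$, and a scheme of cost at most $m^{1/2+\delta}W$ that applies $T(\mathrm{Id})$ to each of $W$ arrays, for every $k$.*

The claim implies the proposition, as follows. Let $f(k)$ be the least length per entry of a circuit for $\mathrm{Id}_W\otimes H_{4^k}$. Split every $T(A)$ into $\operatorname{rank}A$ gates of rank one. For large $k$, each of these consists of $4^{(m-1)k}$ copies of $H_{4^k}$, and that number is divisible by $W$. Treating any leftover bits by butterflies gives
$$f(k)\le m^{1/2+\delta}f(\lfloor k/m\rfloor)+O(1),$$
so $f(k)=O(k^{1/2+\delta})$. To compute $\widetilde H_n$, treat $\log W$ or $\log W+1$ of its bits by butterflies, leaving an even number. These bits supply the $W$ copies needed for the rest, and $\widetilde H_{4^k}=i^kH_{4^k}$.

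We now prove the claim. All $T(A)$ are diagonal in the basis of characters. We may therefore fix $B$ and treat each wire as a scalar. Let $b=(B_{11},\dots,B_{mm})\in\{0,1\}^m$. Our goal is multiplication by $(-1)^{|b|}$.

**Two matrices of low rank.** Let $q$ be a large power of two. Index $1,\dots,m$ by the $(q^2-1)$-element subsets of a set of size $g$. If sets $i$ and $j$ meet in $x$ points, put
$$\Gamma_{ij}=\binom{x}{q-1}\bmod2,\qquad L_{ij}=\prod_{l=1}^{q-1}\frac{x-(lq-1)}{q^2-lq}.$$
Both matrices are symmetric and have unit diagonal. By Lucas' theorem, $\Gamma_{ij}=1$ exactly when $x\equiv-1\pmod q$. Hence, for $i\ne j$, either $\Gamma_{ij}=0$ or $L_{ij}=0$.

The number $\binom xl$ counts common $l$-element subsets, so it defines a matrix of rank at most $\binom gl$. It follows that $\Gamma$ over $\mathbb F_2$ and $L$ over $\mathbb Q$ have rank at most $h=\sum_{l<q}\binom gl$. For fixed $q$ and growing $g$, we have $h=O(m^{1/(q+1)})$. Write
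$$\Gamma_{ij}=u_i\cdot v_j\quad(u_i,v_j\in\mathbb F_2^h),\qquad L_{ij}=\sum_{t=1}^h\alpha_{it}\beta_{jt}\quad(\alpha_{it},\beta_{jt}\in\mathbb Q).$$

**Computing a Hamming weight.** Index the $W$ wires by $(X,Y,c,z)$, where $X,Y\in\mathbb F_2^{m\times h}$ and $c,z\in\mathbb F_2^m$. Let $\mathcal O$ multiply each wire by $(-1)^{\langle XY^T,B\rangle}$. This costs at most $hW$.

Let $e_i$ be the standard basis vectors of $\mathbb F_2^m$. Let $P_i$ be the wire permutation $X\mapsto X+e_iu_i^T$, and let $Q_j$ be $Y\mapsto Y+e_jv_j^T$. Put $\widehat P_i=\mathcal OP_i\mathcal O$. The $\widehat P_i$ are commuting involutions, as are the $Q_j$. From the definition of $\mathcal O$,
$$Q_j\widehat P_i=(-1)^{B_{ij}\Gamma_{ij}}\,\widehat P_iQ_j .$$
Consequently the commutator $K_i=[\widehat P_i,Q_i]$ satisfies $K_i^2=-4b_i$. Also $K_i$ and $K_j$ commute whenever $\Gamma_{ij}=0$.

Let $N_1,\dots,N_m$ be any rational matrices acting on the indices $(c,z)$. For $i\neq j$ we have $L_{ij}[\widehat P_i,Q_j]=0$. Therefore
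$$\sum_iN_iK_i=\sum_{i,j}L_{ij}N_i[\widehat P_i,Q_j]=\sum_{t=1}^h\Big[\mathcal O\Big(\sum_i\alpha_{it}N_iP_i\Big)\mathcal O,\ \sum_j\beta_{jt}Q_j\Big].\tag{D.1}$$
The right side uses $\mathcal O$ exactly $4h$ times.

Let $\mathsf X_i$ flip the bit $z_i$, and let $\mathsf Z_i$ multiply by $(-1)^{z_i}$. The matrices $\gamma_i=\mathsf Z_1\cdots\mathsf Z_{i-1}\mathsf X_i\mathsf Z_i^{c_i}$ anticommute in pairs and satisfy $\gamma_i^2=(-1)^{c_i}$. In the following double sum, the terms $(i,j)$ and $(j,i)$ cancel for $i\ne j$:
$$\sum_{t=1}^h\Big(\sum_i\alpha_{it}\gamma_iK_i\Big)\Big(\sum_j\beta_{jt}\gamma_jK_j\Big)=\sum_{i,j}L_{ij}\gamma_i\gamma_jK_iK_j=-4\sum_i(-1)^{c_i}b_i .$$
Let $\mathbf w$ multiply each wire by the Hamming weight $|c\oplus b|=|c|+\sum_i(-1)^{c_i}b_i$. By (D.1) and the last identity, $\mathbf w$ costs at most $8h^3W$.

**Computing its parity.** Put $J=\lceil\sqrt{m\ln m}\,\rceil$, and let $\Omega$ be the set of integers within $J$ of $m/2$. Let $\phi$ be the polynomial of degree at most $2J$ that interpolates $(-1)^j$ on $\Omega$. Let $\psi(x)=\prod_{j\in\Omega}(x-j)$. By Hoeffding's inequality, the set $\mathcal E=\{c:|c|\notin\Omega\}$ has at most $2^{m+1}/m^2$ elements.

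Choose $|\mathcal E|$ rows of the invertible matrix $((-1)^{S\cdot c})_{S,c}$ that are independent on the columns in $\mathcal E$. Call the resulting $|\mathcal E|\times2^m$ matrix $R$. Both $\Psi=\operatorname{diag}\psi(|c|)$ and $\operatorname{diag}\big((-1)^{|c|}-\phi(|c|)\big)$ are supported on $\mathcal E$, and $R\Psi$ is invertible on those columns. Hence some rational matrix $V$ satisfies
$$\operatorname{diag}\big((-1)^{|c|}-\phi(|c|)\big)=\Psi R^TVR\,\Psi .$$
Conjugate this identity by the translation $c\mapsto c\oplus b$. With $D_b=\operatorname{diag}\big((-1)^{S\cdot b}\big)$, where $S$ ranges over the chosen rows, we get
$$(-1)^{\mathbf w}=\phi(\mathbf w)+\psi(\mathbf w)\,R^TD_bVD_bR\,\psi(\mathbf w).$$

The polynomials use $\mathbf w$ at most $6J+2$ times. Each $D_b$ applies gates $T(\operatorname{diag}S)$, of rank at most $m$, to at most $2W/m^2$ wires. Finally, multiplying by the fixed signs $(-1)^{|c|}$ turns $(-1)^{\mathbf w}$ into $(-1)^{|b|}$.

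The total cost is $O(\sqrt{m\log m}\,h^3W)$. Choose $q$ with $3/(q+1)<\delta$, and then take $g$ large. The cost is then at most $m^{1/2+\delta}W$, which proves the claim. ∎
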